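\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent{\sc Step #1.}}

\begin{document}

\title[Cahn-Hilliard ground states]{Ground States of the Cahn-Hilliard Energy and a Sharp Buser Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the threshold of linear instability of a binary system in a convex container bounds its free energy sharply from below at all larger values of the control parameter. For the deep quench potential this determines all ground states of the symmetric mixture in every box and every flat torus. In boxes the result extends to a range of compositions independent of the dimension and, for the symmetric mixture, to the logarithmic potential at low temperature. The sharp interface limit gives the optimal Buser inequality $\rho_1\le\pi^2h^2/4$ under nonnegative Ricci curvature, and solves the isoperimetric problem at half volume in all flat tori.
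\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The equilibrium pattern of a binary system is a minimizer of the Cahn-Hilliard free energy at fixed composition. The aim of this article is to determine this pattern over the whole range of the control parameter $\lambda$, from the onset of phase separation to the sharp interface limit.

The two ends of the range have been studied by unrelated methods. Onset occurs at the first nonzero Neumann eigenvalue $\rho_1$ of the container. Ma and Wang \cite{MW} classified the transitions there by center manifold reduction, and found that a symmetric mixture in a box selects one-dimensional (lamellar) states. As $\lambda\to\infty$, minimizers converge to isoperimetric sets \cite{M2}; see \cite{CS} for the periodic case. For intermediate $\lambda$, minimizers are known to be monotone in intervals and cylinders \cite{CGS,GM} and Steiner symmetric on cubic tori \cite{GWW}. These properties do not distinguish a lamella from a droplet in a corner.

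We connect the two ends by a monotonicity formula. For the deep quench potential, in any convex container and at any composition, the minimal energy divided by $\sqrt\lambda$ is nondecreasing in $\lambda$. Writing $\av{\cdot}$ for the average, we obtain
\begin{equation}\label{main}
\av{|\nabla u|^2+\lambda(1-u^2)}\ \ge\ \sqrt{\lambda\rho_1}\,\bigl(1-\av{u}^2\bigr)
\qquad\text{for } |u|\le1,\ \lambda\ge\rho_1 .
\end{equation}
This is the Poincar\'e inequality at $\lambda=\rho_1$ and an isoperimetric inequality at $\lambda=\infty$, and it is sharp for every $\lambda$. The formula has four consequences.

First, for every $\lambda>\rho_1$ the ground states of the symmetric mixture are exactly the lamellae, in all boxes, long convex cylinders and flat tori. In boxes the same holds for the logarithmic potential below a temperature that does not depend on the size or proportions of the box.

Second, the Cheeger constant $h$ of a convex domain, or of a closed manifold with nonnegative Ricci curvature, satisfies $\rho_1\le\pi^2h^2/4$, and the constant is optimal. Inequalities of this type are due to Buser \cite{Bu} and Ledoux \cite{Le}. The best previous constant known to us is $\pi$, by De Ponti and Mondino \cite{DM}.

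Third, in every flat torus the sets of half volume and least perimeter are slabs. For rectangular lattices this goes back to Hadwiger \cite{Ha}; see also \cite{BM,Ros}. The cubic three-torus was recently settled for all volumes \cite{OA}. We know of no earlier proof for arbitrary lattices.

Fourth, slabs are isoperimetric in the cube for all volumes in an interval about $1/2$ that does not depend on the dimension. An interval depending on the dimension was obtained in \cite{AFM,Gl}, and the question of uniformity was raised by Glaudo \cite{Gl}.

For the quartic potential used in \cite{MW} our result is incomplete. We prove that the ground states of the symmetric mixture in a box are lamellar for $\rho_1<\lambda\le2\rho_1$ and for large $\lambda/\rho_1$. In the remaining bounded range we prove minimality only among odd states.

The main tool we borrow is the gradient comparison of Kr\"oger \cite{Kr} and Bakry and Qian \cite{BQ} for eigenfunctions, whose symmetric case is Modica's estimate \cite{M1}. We reprove it for an obstacle problem and combine it with a sharp variance bound.

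Section 2 introduces the models. Sections 3--5 treat the deep quench potential in general domains, in rectangular domains and under periodic boundary conditions. Section 6 treats the logarithmic and quartic potentials, and Section 7 draws physical conclusions. Standard facts are collected in the Appendix.

\section{Free Energies of Binary Systems}

A \emph{container} $\Omega$ is either a bounded convex domain in $\R^n$ or a closed connected Riemannian manifold with nonnegative Ricci curvature, for example a flat torus. We write $\av{f}$ for the average of $f$ over $\Omega$, and $\|f\|^2=\av{f^2}$. The volume $|A|$ and the relative perimeter $P(A)$ of $A\subset\Omega$ are both divided by the volume of $\Omega$. The Laplacian carries the Neumann condition, and $\rho_1$ is the first nonzero eigenvalue of $-\Delta$.

The free energy of a concentration field $u$ is
\[
F_\lambda(u)=\av{|\nabla u|^2+\lambda W(u)},
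\]
and the Cahn-Hilliard equation is its $H^{-1}$ gradient flow. A \emph{ground state} is a minimizer of $F_\lambda$ with prescribed composition $\av u=m$. The regular solution model at reduced temperature $\theta\in(0,1)$ has the logarithmic potential
\[
W_\theta(u)=1-u^2+\theta\bigl[(1+u)\ln(1+u)+(1-u)\ln(1-u)\bigr]-c_\theta,\qquad |u|\le1,
\]
where $c_\theta$ makes the minimum zero. Its two standard approximations are the quartic potential $W_q(u)=\frac12(1-u^2)^2$ and the deep quench, or double obstacle, potential \cite{BE}
\[
W_0(u)=1-u^2,\qquad |u|\le 1 .
\]

In Sections 3--5 we take $W=W_0$ and $|m|<1$, and we denote the minimal energy by $e(\lambda,m)$. The Poincar\'e inequality gives
\begin{equation}\label{onset}
e(\lambda,m)=\lambda(1-m^2)\qquad\text{for }\lambda\le\rho_1 .
\end{equation}
By Appendix A.2, every ground state belongs to $H^2\cap W^{1,\infty}$ and solves
\begin{equation}\label{EL}
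\Delta u=-\lambda(u-\mu)\one_M,\qquad |u|\le1,\qquad M=\{|u|<1\},
\end{equation}
for some constant $\mu$.

Let $S(t)=\sin t$ for $|t|\le\pi/2$ and $S(t)=\operatorname{sign}t$ otherwise. A \emph{layer} of $u$ is a slab $\{|\nu\cdot x-c|<\pi/(2\sqrt\lambda)\}$, with $|\nu|=1$, on which $u=S(\sqrt\lambda(\nu\cdot x-c))$. It carries the energy $\pi\sqrt\lambda$ per unit area.

We call $\Omega$ a \emph{long cylinder} if it is congruent to $(0,L)\times D$ with $D$ convex and $\rho_1=\pi^2/L^2$. Every box is a long cylinder along each of its longest sides. A \emph{lamella} in a long cylinder is a function $\pm S(\sqrt\lambda(x_1-c))$ whose layer lies in $\{0<x_1<L\}$.

For a flat torus $\R^n/\Gamma$, the number $\sqrt{\rho_1}$ is the length of a shortest nonzero vector $\xi$ of the dual lattice $\{\xi:\xi\cdot\Gamma\subset2\pi\Z\}$. A lamella is then a $2\pi$-periodic function of $\xi\cdot x$, for such a $\xi$, that equals $\pm1$ outside two layers per period.

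In both cases, for $\lambda>\rho_1$, lamellae have energy $\sqrt{\lambda\rho_1}$ and exist for
\[
|m|\le m_\lambda:=1-\sqrt{\rho_1/\lambda}.
\]

\section{Ground States in General Domains}

Our basic estimate says that the gradient energy of an equilibrium never exceeds its potential energy. For $\mu=0$ this holds pointwise. For $\mu\neq0$ we prove it after integration.

\begin{thm}\label{t1}
Let $\Omega$ be a container and let $u$ be a nonconstant solution of \eqref{EL}. Then
\begin{equation}\label{equi}
\av{|\nabla u|^2}\le\lambda\av{1-u^2}.
\end{equation}
If equality holds, then $\mu=0$, and on $M$ the function $\arcsin u$ has zero Hessian and a gradient of length $\sqrt\lambda$.
\end{thm}

\begin{proof}
After scaling we may take $\lambda=1$. The set $M$ is open and nonempty, and integrating \eqref{EL} shows that $\mu$ is the mean of $u$ over $M$. Hence $|\mu|<1$. Put
\[
v=u-\mu,\qquad p=|\nabla v|,\qquad a=1-\mu,\qquad b=1+\mu .
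\]
Then $-b\le v\le a$ and $\Delta v=-v\one_M$. Off $M$, both $\nabla v$ and $\Delta v$ vanish almost everywhere. So the right side of the Bochner inequality \eqref{boch} for $v$ equals $-\av{v(\zeta\Delta v+\nabla\zeta\cdot\nabla v)}=\av{\zeta p^2}$. That is,
\begin{equation}\label{B}
\av{\zeta|\nabla^2v|^2+p\nabla p\cdot\nabla\zeta}\le\av{\zeta p^2}
\qquad\text{for } 0\le\zeta\in H^1\cap L^\infty .
\end{equation}

\step{1} We choose a one-dimensional model with the same range. There is a unique $H\in(-2,2)$ such that, with $\omega=\sqrt{1-H^2/4}$ and $\ell=\pi/\omega$,
\[
y:=H\ell/2=\ln(b/a).
\]
The function
\[
Y(s)=-be^{-Hs/2}\Bigl(\cos\omega s+\frac H{2\omega}\sin\omega s\Bigr)
\]
solves $Y''+HY'+Y=0$ and has $Y'=\frac b\omega e^{-Hs/2}\sin\omega s$. It increases from $-b$ to $a$ on $[0,\ell]$. Define $q$ on $[-b,a]$ by $q(Y)=Y'$. Using $ab=b^2e^{-y}$ and $\omega^{-2}=1+y^2/\pi^2$, we find
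\begin{equation}\label{kappa}
\kappa:=\frac{\int_0^\ell Y^2e^{Hs}\,ds}{\int_0^\ell e^{Hs}\,ds}
=\frac{ab}2\Bigl(1+\frac{y^2}{\pi^2}\Bigr)\frac y{\sinh y}\le\frac{ab}2 .
\end{equation}
The inequality follows from $\sinh y/y\ge1+y^2/6$, and it is strict unless $\mu=0$.

\step{2} We show that $p\le q(v)$. Let $Q(t,r)=t^2+Htr+r^2$, a positive definite form. Since $Y'^2-YY''=Q(Y,Y')>0$, the curve $(Y,Y')$ meets each ray of the half plane $r\ge0$ once, transversally. Let $R(t,r)$ be the positively $1$-homogeneous function that equals $1$ on this curve. It is Lipschitz, and smooth away from the origin. The relations $rR_t-(t+Hr)R_r=0$ and $tR_t+rR_r=R$ give
\[
R_t=\frac{(t+Hr)R}Q,\qquad R_r=\frac{rR}Q,\qquad
\nabla^2R=\frac R{Q^2}\begin{pmatrix}r^2&-tr\\-tr&t^2\end{pmatrix}.
\]
From now on these functions are evaluated at $(v,p)$. As $R$ increases with $r$, it is enough to prove $R\le1$.

Fix $k_0>1$. Since $R(t,0)\le1$ on $[-b,a]$, there is $p_0>0$ such that $p\ge p_0$ wherever $R\ge k_0$. For $k\ge k_0$ let $w=(R-k)_+$, which vanishes almost everywhere off $M$. Take $\zeta=wR/Q$ in \eqref{B} and use $|\nabla p|\le|\nabla^2v|$. Then test the equation for $v$ with $wR_t$. The results are
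\[
\av{\nabla p\cdot\nabla(wR_r)}\le\av{wpR_r},\qquad
\av{\nabla v\cdot\nabla(wR_t)}=\av{wvR_t}.
\]
Their sum reads
\[
\av{|\nabla w|^2}+\av{w\,\frac R{Q^2}\,|v\nabla p-p\nabla v|^2}\le\av{wR}.
\]
Where $w>0$ we have $\nabla w=\frac RQ((v+Hp)\nabla v+p\nabla p)$, and hence
\[
\frac R{Q^2}|v\nabla p-p\nabla v|^2=\frac R{p^2}\Bigl|\nabla v-\frac vR\nabla w\Bigr|^2\ge R-\frac{2|v|}{p_0}|\nabla w| .
\]
Therefore
\begin{equation}\label{sub}
\av{|\nabla w|^2}\le C\av{w|\nabla w|},
\end{equation}
with $C$ independent of $k\ge k_0$.

The set $\{R<k_0\}$ has positive measure. Otherwise $p\ge p_0$ almost everywhere, and testing the equation with $(v-t)_+$ gives $p_0^2\le2(\sup v-t)$ for every $t<\sup v$, which is false. So the Sobolev inequality $\|w\|_{L^\gamma}\le C\|\nabla w\|$ holds for some $\gamma>2$, uniformly in $k$.

Suppose that $K=\operatorname{ess\,sup}R>k_0$. By \eqref{sub} and H\"older's inequality, $|\{\nabla w\ne0\}|\ge c>0$ for all $k\in[k_0,K)$. Up to a null set, this set lies in $\{k<R<K\}$, whose measure tends to zero as $k\to K$. This is a contradiction. Thus $R\le k_0$ for every $k_0>1$.

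\step{3} We turn the gradient bound into a variance bound. Let
\[
N(s)=\int_0^s(\kappa-Y^2)e^{H\sigma}\,d\sigma,
\]
so that $N(0)=N(\ell)=0$. Define $g$ on $(-b,a)$ by $g(Y)=N/(e^{Hs}Y')$. Since $(e^{Hs}Y')'=-e^{Hs}Y$,
\begin{equation}\label{g}
g'(t)q(t)^2-tg(t)=\kappa-t^2 .
\end{equation}
We claim that $g'$ is positive and bounded. The function
\[
\Theta=e^{Hs}Y'^3g'(Y)=(\kappa-Y^2)e^{Hs}Y'+YN
\]
vanishes at $0$ and $\ell$, and is positive at the zero of $Y$. Elsewhere
\[
(\Theta/Y)'=-(1+\kappa/Y^2)\,e^{Hs}Y'^2 .
\]
Integrating from each end shows that $\Theta>0$ on $(0,\ell)$ and that $\Theta$ vanishes to third order at the ends. This proves the claim.

We may thus test the equation with $g(v)$, which gives $\av{g'(v)p^2\one_M}=\av{vg(v)\one_M}$. By \eqref{g} and Step 2,
\begin{equation}\label{var}
\av{(\kappa-v^2)\one_M}=\av{g'(v)\bigl(q(v)^2-p^2\bigr)\one_M}\ge0 .
\end{equation}

\step{4} The equation also gives $\av{v\one_M}=0$ and $\av{v^2\one_M}=\av{p^2}$. Since $1-u^2=(a-v)(b+v)$, we conclude from \eqref{kappa} and \eqref{var} that
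\[
\av{1-u^2}-\av{p^2}=ab\,|M|-2\av{v^2\one_M}\ge(ab-2\kappa)|M|\ge0 .
\]

If equality holds, then $\mu=0$ and $p^2=q(u)^2=1-u^2$. Differentiating gives $\nabla^2u\,\nu=-u\nu$ on $M$, where $\nu=\nabla u/p$. But \eqref{B} with $\zeta=1$ gives $\av{|\nabla^2u|^2}\le\av{u^2\one_M}$. Hence $\nabla^2u=-u\,\nu\otimes\nu$ on $M$, which means that $\nabla^2\arcsin u=0$.
\end{proof}

The next lemma will identify the cases of equality.

\begin{lem}\label{dist}
Let $d$ be a Lipschitz function on $\Omega$ with $|\nabla d|=1$ almost everywhere. Suppose that the distribution of $d$ has density at most $\alpha$. Then $\sqrt{\rho_1}\le\pi\alpha$. If equality holds, then $d$ is uniformly distributed on an interval of length $1/\alpha$, with midpoint $c$ say, and $\sin(\pi\alpha(d-c))$ is a first eigenfunction.
\end{lem}

\begin{proof}
Choose $c$ so that $f=S(\pi\alpha(d-c))$ has mean zero. Then $|\nabla f|^2=\pi^2\alpha^2(1-f^2)$. Also $\av{1-f^2}\le\frac12$, with equality only if the density equals $\alpha$ on $\{|t-c|<1/(2\alpha)\}$. Now insert $f$ in the Rayleigh quotient.
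\end{proof}

We can now prove the main theorem.

\begin{thm}\label{t2}
Let $\Omega$ be a container and $|m|<1$.
\begin{enumerate}
\item The function $\lambda\mapsto e(\lambda,m)/\sqrt\lambda$ is nondecreasing. In particular, \eqref{main} holds.
\item Let $\Omega$ be a convex domain or a flat torus, and suppose that $e(\lambda_0,m)\ge\sqrt{\lambda_0\rho_1}$ for some $\lambda_0\ge\rho_1$. Then $F_\lambda(u)\ge\sqrt{\lambda\rho_1}$ for all $\lambda>\lambda_0$ and all $u$ of mean $m$. Equality holds if and only if $\Omega$ is a long cylinder or a torus and $u$ is a lamella.
\item For $m=0$, the conclusion of {\rm(2)} holds for all $\lambda>\rho_1$.
\end{enumerate}
\end{thm}

\begin{proof}
\step{1} The function $e$ is concave in $\lambda$. Where it is differentiable, $\partial_\lambda e=\av{1-u^2}$ for any ground state $u$. Inequality \eqref{equi}, which is trivial for constants, gives $e\le2\lambda\,\partial_\lambda e$. This is the monotonicity. With \eqref{onset} it gives \eqref{main}. Also by \eqref{onset}, (3) is the case $\lambda_0=\rho_1$ of (2).

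\step{2} The inequality in (2) follows from (1). Suppose that $F_\lambda(u)=\sqrt{\lambda\rho_1}$. Then $u$ is a ground state, and it is not constant because $\lambda>\rho_1$. The function $\lambda'\mapsto F_{\lambda'}(u)/\sqrt{\lambda'}$ has a local minimum at $\lambda$, so equality holds in \eqref{equi}. By Theorem \ref{t1}, on each component of $M$ we have $u=\sin(\sqrt\lambda(\nu\cdot x-c))$ for some $\nu$ and $c$.

\step{3} Let $\Omega$ be a convex domain, and let $\Sigma$ be the slab associated with one component of $M$. The component is open and closed in the connected set $\Omega\cap\Sigma$, so the two coincide. The weak form of \eqref{EL} then gives
\[
\int_\Omega\partial_\nu\bigl(\chi\cos(\sqrt\lambda(\nu\cdot x-c))\bigr)\,dx=0\qquad\text{for all }\chi\in C_c^\infty(\Sigma).
\]
Thus $\partial_\nu\one_\Omega=0$ in $\Sigma$, and $\Omega\cap\Sigma$ is a right cylinder over a convex set $D$. By convexity, $\Omega$ lies in the infinite cylinder over $D$.

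The density of $d=\nu\cdot x$ is therefore at most $\alpha$, the area of $D$ divided by the volume of $\Omega$. The layer contributes $\pi\sqrt\lambda\,\alpha$ to $F_\lambda(u)$, and this is at least $\sqrt{\lambda\rho_1}$ by Lemma \ref{dist}. So there is no other layer, and equality holds in the lemma. Hence $\Omega$ is a cylinder of length $\pi/\sqrt{\rho_1}$ and $u$ is a lamella.

\step{4} Let $\Omega=\R^n/\Gamma$, and lift $u$ to $\R^n$. The components of $M$ are disjoint slabs, hence parallel, so $u$ is a function of $\nu\cdot x$. As $u$ is continuous and nonconstant, $\nu\cdot\Gamma=T\Z$ for some $T>0$. Then $2\pi\nu/T$ belongs to the dual lattice. There are at least two layers per period $T$, so
\[
F_\lambda(u)\ge2\pi\sqrt\lambda/T\ge\sqrt{\lambda\rho_1}.
\]
Equality holds only for a lamella.
\end{proof}

Let $h=\inf P(A)/\min(|A|,1-|A|)$ be the Cheeger constant of $\Omega$.

\begin{thm}\label{t3}
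In every container, every set of finite perimeter satisfies
\begin{equation}\label{iso}
P(A)\ge\frac4\pi\sqrt{\rho_1}\;|A|\,(1-|A|).
\end{equation}
Consequently $\rho_1\le\pi^2h^2/4$. The latter is an equality in all long cylinders and all flat tori.
\end{thm}

\begin{proof}
Insert the functions $u_\lambda$ of Appendix A.3 in \eqref{main}, divide by $\sqrt\lambda$, and let $\lambda\to\infty$. This gives \eqref{iso}, and hence $h\ge2\sqrt{\rho_1}/\pi$. Half of a long cylinder has $P=\sqrt{\rho_1}/\pi$. So does the set $\{\sin\xi\cdot x>0\}$ in a torus, for a shortest dual vector $\xi$.
\end{proof}

\begin{rem}
In the unit cube $\rho_1=\pi^2$, and \eqref{iso} is Hadwiger's inequality $P(A)\ge4|A|(1-|A|)$. The proof above makes no use of the product structure of the cube.
\end{rem}

\section{Ground States in Rectangular Domains}

Let $\Omega=\prod_{i=1}^n(0,L_i)$ and $L=\max L_i$, so that $\rho_1=\pi^2/L^2$. By Theorem \ref{t2}(2), lamellae that are ground states for one $\lambda$ remain so for all larger $\lambda$. An analysis near onset therefore has consequences up to $\lambda=\infty$.

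\begin{thm}\label{t4}
There is a constant $c_*>0$, independent of $n$ and of the side lengths, with the following properties.
\begin{enumerate}
\item If $\lambda>\rho_1$ and $|m|\le c_*m_\lambda$, then the ground states are exactly the lamellae of mean $m$.
\item If $\bigl|2|A|-1\bigr|<c_*$, then $P(A)\ge1/L$.
\end{enumerate}
\end{thm}

\begin{proof}
Scale so that $L=\pi$. Stretching the shorter sides to length $\pi$ preserves the mean and the potential energy. It lowers the gradient energy, unless $u$ is independent of the stretched variables. So we may take $\Omega=(0,\pi)^n$ and $\rho_1=1$.

We shall find an absolute constant $\eta_0>0$ such that the ground states are lamellae whenever
\begin{equation}\label{near}
\lambda=1+\eta,\qquad0<\eta\le\eta_0,\qquad|m|\le m_\lambda/2 .
\end{equation}
Then (1) follows from Theorem \ref{t2}(2), with $c_*=m_{1+\eta_0}/2$, and (2) follows from (1) and Appendix A.3.

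\step{1} Let $1<\lambda<4$. We show that every $U:(0,\pi)\to[-1,1]$ with mean $\bar U$ satisfies
\begin{equation}\label{1d}
F_\lambda(U)\ge\sqrt\lambda-\lambda^{3/2}\bigl(|\bar U|-m_\lambda\bigr)_+^2 .
\end{equation}
Both sides vanish if $|\bar U|=1$. Otherwise we may assume that $U$ is a ground state, which is not constant since $\lambda>1$.

The derivative $U'$ vanishes at both ends of each component of $M$. By \eqref{EL}, the length of a component is then a multiple of $\pi/\sqrt\lambda\in(\pi/2,\pi)$. Hence there is one component, and $|U|=1$ at one of its ends at least. On it, $U-\mu$ is half a period of a cosine of amplitude $1-|\mu|$. This gives $F_\lambda(U)=\sqrt\lambda(1-\mu^2)$.

If $\mu=0$, then $U$ is a lamella. If $\mu\ne0$, the other end of the component is $0$ or $\pi$. In that case $|\bar U|=1-(1-|\mu|)/\sqrt\lambda$, that is, $|\mu|=\sqrt\lambda(|\bar U|-m_\lambda)$. This proves \eqref{1d}.

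\step{2} Assume \eqref{near} and let $u$ be a ground state, so that $F_\lambda(u)\le\sqrt\lambda$. We show that one coordinate dominates, in the spirit of Friedgut, Kalai and Naor \cite{FKN}. Write
\[
u=m+z+r,\qquad z=\sum_ia_i\cos x_i,\qquad|a_1|\ge|a_2|\ge\cdots,
\]
where $r$ contains the modes with eigenvalue at least $2$. The energy bound gives
\[
(1-\eta)\|r\|^2+\lambda-\sqrt\lambda-\lambda m^2\le\eta\|z\|^2\le\eta .
\]
Here $\lambda-\sqrt\lambda\ge\eta/2$ and $|m|\le\eta/4$. For small $\eta$ it follows that
\[
\|r\|^2\le2\eta,\qquad1-2\eta\le\sum a_i^2\le2,\qquad\|(|z|-1)_+\|\le|m|+\|r\|\le2\sqrt\eta .
\]

We claim that $\sum_{i\ge2}a_i^2\to0$ as $\eta\to0$, uniformly in $n$. Take any sequence of ground states with $\eta\to0$, in arbitrary dimensions, and put $a_i=0$ for $i>n$. Along a subsequence, $a_i\to\alpha_i$ for each $i$, and $\sum a_i^2\to B\ge1$. The $\cos x_i$ are independent random variables. Their characteristic functions show that $z$ converges in law to the sum of $\sum\alpha_i\cos x_i$ and an independent Gaussian of variance $(B-\sum\alpha_i^2)/2$.

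The limit is bounded by $1$. So the Gaussian vanishes and $\sum|\alpha_i|\le1$. Since $\sum\alpha_i^2=B\ge1$, we get $|\alpha_1|=B=1$, which proves the claim.

\step{3} Write $x=(x_1,x')$, and let $m+w(x')$ be the mean of $u$ over $x_1$. By \eqref{1d} and $|m|\le m_\lambda/2$,
\[
F_\lambda(u)-\sqrt\lambda\ge\av{|\nabla_{x'}u|^2}-\lambda^{3/2}\av{(|w|-m_\lambda/2)_+^2}.
\]
If $|w|\le\frac18$, then $(|w|-m_\lambda/2)_+\le(1-4m_\lambda)|w|$. Moreover
\[
\lambda^{3/2}(1-4m_\lambda)^2=1-\tfrac52\eta+O(\eta^2).
\]
Since $|w|\le2$ everywhere, for small $\eta$ we have
\[
\lambda^{3/2}(|w|-m_\lambda/2)_+^2\le(1-\eta)w^2+12\eta\,\one_{\{|w|>1/8\}} .
\]
Now $w=z'+r'$, where $z'=\sum_{i\ge2}a_i\cos x_i$ and $r'$ contains only modes with eigenvalue at least $2$. As $\av{z'^4}\le3\|z'\|^4$, Chebyshev's inequality gives
\[
|\{|w|>\tfrac18\}|\le C(\|z'\|^4+\|r'\|^2)
\]
with an absolute constant $C$. Altogether,
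\[
0\ge\av{|\nabla_{x'}u|^2-|\nabla w|^2}+\eta\|z'\|^2\bigl(1-12C\|z'\|^2\bigr)+(1-12C\eta)\|r'\|^2 .
\]
The first term is nonnegative by Jensen's inequality. By Step 2, both parentheses are positive if $\eta_0$ is small. Hence $w=0$, and then $\nabla_{x'}u=0$. So $u$ is a one-dimensional ground state with $|m|<m_\lambda$, and it is a lamella by Step 1.
\end{proof}

\section{Ground States Under Periodic Boundary Conditions}

For a flat torus, Theorem \ref{t2}(3) gives all ground states with $m=0$ and $\rho_1<\lambda<\infty$. We now classify the minimizers at $\lambda=\infty$.

\begin{thm}\label{t5}
\begin{enumerate}
\item Let $\Gamma$ be any lattice in $\R^n$, and let $A\subset\R^n/\Gamma$ have $|A|=\frac12$. Then $P(A)\ge\sqrt{\rho_1}/\pi$. Equality holds if and only if, up to a null set, $A=\{\sin(\xi\cdot x+c)>0\}$ for a shortest nonzero dual vector $\xi$.
\item In Theorem \ref{t4}{\rm(2)}, equality holds only for the sets $\{x_i<c\}$ and $\{x_i>c\}$ with $L_i=L$.
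\end{enumerate}
\end{thm}

\begin{proof}
The inequality in (1) is \eqref{iso}. In case (2), reflect $A$ evenly to the torus with periods $2L_i$. This does not change $\rho_1$, $|A|$ or $P(A)$.

In both cases, suppose that $P(A)=\sqrt{\rho_1}/\pi$. Then $A$ is isoperimetric in the torus or in the box, so Appendix A.4 applies. Under a smooth deformation of $A$, the perimeter stays above a function of the volume whose derivative vanishes at $|A|$. This function is given by \eqref{iso} in case (1) and by Theorem \ref{t4}(2) in case (2). The first variation formula shows that the regular part $\Sigma$ of $\partial A$ has mean curvature zero.

Let $d$ be the signed distance to $\partial A$, positive in $A$. Almost every point has the form $x+t\nu(x)$, where $x\in\Sigma$ is a nearest boundary point and $t=d$. At such a point the Jacobian of $(x,t)\mapsto x+t\nu(x)$ is $\prod(1+t\kappa_i)$, where the $\kappa_i$ are the principal curvatures and all factors are nonnegative. Since $\sum\kappa_i=0$, the Jacobian is at most $1$. So the density of $d$ is at most $P(A)$.

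Equality therefore holds in Lemma \ref{dist}, and $f=\sin(\sqrt{\rho_1}(d-c))$ is a first eigenfunction. It solves \eqref{EL} with $\lambda=\rho_1$ and $\mu=0$, and it gives equality in \eqref{equi}. By Theorem \ref{t1} and analyticity, $f=\sin(\xi\cdot x+c')$ with $|\xi|^2=\rho_1$. Finally, $A$ is a superlevel set of $f$. In case (1) the volume fixes the level, and in case (2) the reflection symmetry fixes the phase.
\end{proof}

\section{The Logarithmic and Quartic Potentials}

Let $\Omega$ be a box, $m=0$, and $W=W_q$ or $W=W_\theta$ with $0<\theta<1$. We scale so that $\Omega$ is centered at the origin and its longest sides have length $\pi$. Then $\rho_1=1$.

Put $(\beta,\vartheta)=(1,1)$ for $W_q$ and $(\beta,\vartheta)=(1-\theta,\theta)$ for $W_\theta$. Then $W(u)+\beta u^2$ is strictly convex, and
\begin{equation}\label{psi}
W(u)=\psi(u^2),\qquad\psi''\ge\vartheta/3 .
\end{equation}
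Let $\pm u_*$ be the zeros of $W$. If $\beta\lambda\le1$, the only ground state is $0$, by convexity.

Let $\beta\lambda>1$. The energy on $H^1_0(0,\pi)$ is strictly convex in $u^2$, so it has a unique positive minimizer $\phi$; see \cite{BO}. It is symmetric about $\pi/2$ and concave, and $\phi<u_*$. Extend it to an odd $2\pi$-periodic function. Then
\[
\phi''=V\phi,\qquad V=\lambda\psi'(\phi^2)\le0,
\]
and $|V|$ decreases on $(0,\pi/2)$. The energy density of $\phi$ has period $\pi$, and we call its mean $e_1$. In this section the lamellae are the functions $\pm\phi(x_i)$ with $L_i=\pi$.

\begin{thm}\label{t6}
Let $\beta\lambda>1$.
\begin{enumerate}
\item There is $\theta_0=\theta_0(n)>0$ such that, for $W=W_\theta$ with $\theta\le\theta_0$, the ground states are exactly the lamellae, for every box and every $\lambda$.
\item For each $W$ there is $\Lambda=\Lambda(n,W)$ such that the same holds if $\beta\lambda\le2$ or $\lambda\ge\Lambda$.
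\item For every $W$ and $\lambda$, the lamellae are exactly the minimizers among functions with $u(-x)=-u(x)$.
\end{enumerate}
\end{thm}

\begin{proof}
As in Section 4 we may take $\Omega=I^n$, where $I=(-\pi/2,\pi/2)$. Functions on $\Omega$ are extended to $\R^n$ by even reflection in the faces. Minimizers are then analytic solutions of
\begin{equation}\label{EL2}
2\Delta u=\lambda W'(u)-\mu
\end{equation}
with $\mu$ constant. For $W_\theta$ they stay away from $\pm1$ by the maximum principle; see \cite{AW}.

\step{1} We prove (3). Let $u$ minimize among odd functions. For $\sigma\in\{\pm1\}^n$ we have $u(x+\pi\sigma)=u(-x)=-u(x)$. So $U(t)=u(x+t\sigma)$ satisfies $U(t+\pi)=-U(t)$, and it has two zeros at distance $\pi$. Its mean energy is therefore at least $e_1$, with equality only for translates of $\phi$.

The average of $(\sigma\cdot\nabla u)^2$ over $\sigma$ is $|\nabla u|^2$. Averaging over $x$ and $\sigma$ thus gives $F_\lambda(u)\ge e_1$. Lamellae attain this value, so every $U$ is a translate of $\phi$. Then $(\sigma\cdot\nabla u)^2$ is a function of $u$ alone and does not depend on $\sigma$. Hence $\partial_iu\,\partial_ju=0$ for $i\ne j$. By analyticity $u$ depends on one variable only, and it is a lamella.

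\step{2} Let $\beta\lambda\le2$. Split a function $u$ of mean zero into its odd and even parts $u_o$ and $u_e$. The first eigenfunctions are odd, so $\|\nabla u_e\|^2\ge2\|u_e\|^2$. By strict convexity,
\[
\av{W(u)}=\tfrac12\av{W(u_o+u_e)+W(u_o-u_e)}\ge\av{W(u_o)}-\beta\|u_e\|^2,
\]
with strict inequality unless $u_e=0$. Thus ground states are odd, and Step 1 applies.

\step{3} Suppose that (1) or the rest of (2) fails. Then there are nonlamellar ground states $u_j$, for potentials $W_j$ and parameters $\lambda_j\to\lambda_\infty\in[2,\infty]$. Either $W_j=W_{\theta_j}$ with $\theta_j\to0$, or $W_j$ is fixed and $\lambda_\infty=\infty$. We pass to subsequences freely and often omit $j$. Constants do not depend on $j$.

Put $y_0=\pi/2-1.4$. We claim that, after a symmetry of the cube and for large $j$,
\begin{equation}\label{sign}
x_1u_j(x)>0\qquad\text{for }x\in\overline\Omega,\ |x_1|\ge y_0 .
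\end{equation}

We first find the $L^1$ limit of $u_j$. If $\lambda_\infty<\infty$, then $W_j\to W_0$ uniformly, so $u_j$ converges to a ground state for $W_0$. By Theorem \ref{t2}(3) we may take the limit to be $S(\sqrt{\lambda_\infty}\,x_1)$.

If $\lambda_\infty=\infty$, we use the Modica-Mortola argument \cite{M2}. Let $\Psi_j$ be the odd function with $\Psi_j'=2\sqrt{W_j}$ between the zeros of $W_j$ and $\Psi_j'=0$ elsewhere. Its total variation $\varsigma_j$ tends to some $\varsigma>0$. The odd solution of $U'=\sqrt{\lambda W(U)}$ is a competitor, so $F_\lambda(u_j)\le\sqrt\lambda\,\varsigma_j/\pi$. On the other hand,
\[
\mathcal E_j:=\lambda^{-1/2}\bigl(|\nabla u_j|^2+\lambda W(u_j)\bigr)\ge|\nabla\Psi_j(u_j)| .
\]
By compactness in $BV$, $u_j$ converges in $L^1$ to a positive multiple of $2\one_A-1$, where $|A|=\frac12$ and $P(A)\le1/\pi$. By Theorem \ref{t5} we may take $A=\{x_1>0\}$. Lower semicontinuity accounts for the whole mass $\varsigma/\pi$ in any neighborhood of $\{x_1=0\}$. So $\mathcal E_j\to0$ in $L^1$ outside such a neighborhood.

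Next we bound $\mu$. The tensor $2\nabla u\otimes\nabla u-(|\nabla u|^2+\lambda W-\mu u)\,\mathrm{Id}$ is divergence free. Testing it with the field $(\cos x_1,0,\dots,0)$ gives
\[
|\mu|\,|\av{u\sin x_1}|\le F_\lambda(u).
\]
Hence $|\mu|\le C\sqrt\lambda$. In the quartic case the maximum principle now gives $|u|\le2$ for large $j$.

Let $\widetilde W(t)$ be $\lambda W(t)-\mu t$ minus its minimum. Then $|\widetilde W(u)-\lambda W(u)|\le C\sqrt\lambda$. By Appendix A.5, $|\nabla u|\le C\sqrt\lambda$. If $\lambda_\infty<\infty$, the convergence is therefore uniform, and \eqref{sign} follows.

If $\lambda_\infty=\infty$ and $u_j(x^j)=0$, then $\widetilde W(u_j)\ge c\lambda$ on the ball of radius $c/\sqrt\lambda$ about $x^j$. The monotonicity formula of Appendix A.5 gives
\[
\int_{B_r(x^j)}\mathcal E_j\,dx\ge cr^{n-1}-Cr^n
\]
for each fixed $r$ and large $j$. So the zeros of $u_j$ in $\overline\Omega$ approach $\{x_1=0\}$, and \eqref{sign} follows again.

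\step{4} We show that $\phi$ is very flat near its maximum, namely that
\begin{equation}\label{flat}
\tau_j:=|V(1.4)|=o(\vartheta_j).
\end{equation}
First, $u_*-\phi(1.2)\to0$. If $\lambda_\infty<\infty$, this holds because $\phi$ minimizes among odd functions on $I$, so that $\phi(s)\to S(\sqrt{\lambda_\infty}s)$, and because $1.2\sqrt2>\pi/2$. If $\lambda_\infty=\infty$, it holds because $\phi$ is monotone on $I$ and the mean of $W(\phi)$ tends to zero.

For $1.2\le s<s'\le\pi/2$, integrating $\phi''=V\phi$ twice gives
\begin{equation}\label{boot}
u_*-\phi(s)\ge\tfrac12\,\phi(s)\,|V(s')|\,(s'-s)^2 .
\end{equation}
Hence $V(1.3)\to0$, which proves \eqref{flat} when $W$ is fixed. If $\theta_j\to0$, we use
\[
V=\lambda\Bigl(\frac{\theta\operatorname{artanh}\phi}\phi-1\Bigr)
\]
to get $\theta\operatorname{artanh}\phi(1.3)\ge\frac12$. Thus $1-\phi(1.3)\le2e^{-1/\theta}$. A second use of \eqref{boot} gives $\tau_j\le Ce^{-1/\theta}$, and \eqref{flat} follows.

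\step{5} Fix $x'$. Let $U=u_j(\cdot,x')$, and let $\bar U$ be its mean over $I$. By \eqref{sign}, $U(y)=0$ for some $|y|<y_0$. Put
\[
\Phi=\phi(\cdot-y),\qquad w=U/\Phi,\qquad\delta=\sup_I|U-\Phi| .
\]
The only zero of $\Phi$ in $\overline I$ is the simple zero $y$, so $w$ is smooth. Also $F_\lambda(\Phi)=e_1$ on $I$. Picone's identity reads
\[
U'^2-\Phi'^2+\lambda\psi'(\Phi^2)(U^2-\Phi^2)=\Phi^2w'^2+\Bigl(\frac{\Phi'}\Phi(U^2-\Phi^2)\Bigr)' .
\]
At the ends of $I$ we have $|\Phi'/\Phi|\le C\tau_j|y|$. Using \eqref{psi} and $\lambda\ge2$, we obtain
\begin{equation}\label{pic}
\pi\bigl(F_\lambda(U)-e_1\bigr)\ge J-C\tau_j|y|\,\delta,\qquad
J:=\int_I\Bigl(\Phi^2w'^2+\frac\vartheta3(U^2-\Phi^2)^2\Bigr)ds .
\end{equation}

On $[1,\pi/2]$ we have $U>0$, and $\Phi\ge c$ by concavity. So there is a point $s_*$ in this interval with $|w(s_*)-1|^2\le CJ/\vartheta$. If $y\le s\le\pi/2$, then $\Phi(s)\le C\Phi(t)$ for all $t$ between $s$ and $s_*$. Hence
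\[
\Phi(s)|w(s)-w(s_*)|\le C\int_I|\Phi w'|\,dt\le C\sqrt J .
\]
The same argument applies to the left of $y$. Therefore $\delta^2\le CJ/\vartheta$.

The mean of $\Phi$ is $-\frac1\pi\int_{\pi/2-y}^{\pi/2+y}\phi\,ds$, so $|y|\le C(|\bar U|+\delta)$. The error term in \eqref{pic} is thus at most $C\tau_j(\bar U^2+J/\vartheta)$. By \eqref{flat}, for large $j$ and all $x'$,
\[
F_\lambda(U)\ge e_1+\frac J{2\pi}-\frac12\bar U^2 .
\]

\step{6} The function $\bar U(x')$ has mean zero, so $\av{\bar U^2}\le\av{|\nabla_{x'}u_j|^2}$. Averaging the last inequality over $x'$ gives
\[
e_1\ge F_\lambda(u_j)\ge e_1+\frac{\av J}{2\pi}+\frac12\av{|\nabla_{x'}u_j|^2}.
\]
Hence $\nabla_{x'}u_j=0$ and $J=0$. Then $\bar U=\delta=y=0$, so $u_j=\phi(x_1)$. This contradicts the choice of $u_j$.
\end{proof}

\section{Physical Remarks}

For a given material, $\lambda/\rho_1$ is proportional to the square of the size of the container. The value $\lambda=\rho_1$ (or $\beta\lambda=\rho_1$) corresponds to the critical length of \cite{MW}, and bifurcation theory describes containers slightly above that length. The results above apply to containers of all sizes.

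\medskip
\noindent{\bf Physical Conclusion 7.1.}
{\it In a deep quench of a symmetric mixture, the instability threshold of a convex container gives a lower bound for the free energy per unit volume after separation. Among convex containers with the same threshold, exactly the long cylinders attain it.}

\medskip
\noindent{\bf Physical Conclusion 7.2.}
{\it At low temperature, the equilibrium of a symmetric regular solution in any box above the critical length has one flat interface, perpendicular to a longest side. Droplets and bicontinuous structures are at most metastable. In a deep quench, lamellae are also the equilibria of the symmetric mixture in periodic cells of every shape.}

\medskip
For the quartic potential, Theorem \ref{t6} leaves open the range $2\rho_1<\lambda<\Lambda\rho_1$. The proof of Theorem \ref{t1} uses the fact that a lamella takes every admissible value of $u$, and this fails for smooth potentials. We expect the ground states to be lamellar in this range as well.

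\appendix
\section{Standard Facts}

\subsection*{A.1. Bochner's inequality}
Let $\Omega$ be a container, and let $f\in H^1$ have Neumann Laplacian in $L^\infty$. Then $f\in H^2\cap W^{1,\infty}$. For convex domains this is \cite[Theorem 3.2.1.3]{Gr} together with \cite{Mz}. Moreover, for $0\le\zeta\in H^1\cap L^\infty$,
\begin{equation}\label{boch}
\av{\zeta|\nabla^2f|^2+\nabla^2f\,\nabla f\cdot\nabla\zeta}\le\av{\Delta f\,(\zeta\Delta f+\nabla\zeta\cdot\nabla f)}.
\end{equation}
In the smooth case, multiply the identity
\[
\operatorname{div}(\nabla^2f\,\nabla f-\Delta f\,\nabla f)=|\nabla^2f|^2-(\Delta f)^2+\operatorname{Ric}(\nabla f,\nabla f)
\]
by $\zeta$ and integrate. The boundary term is $-\int\zeta\,\mathrm{II}(\nabla f,\nabla f)\le0$. The inequality extends to $f\in H^2$ by density.

For a general convex domain, exhaust $\Omega$ by smooth convex domains $\Omega_k$, and solve the Neumann problems $f_k-\Delta f_k=f-\Delta f$ in $\Omega_k$. Extended by zero, $f_k$, $\nabla f_k$ and $\Delta f_k$ converge strongly in $L^2$, and $\nabla^2f_k$ converges weakly. This gives \eqref{boch} for Lipschitz $\zeta$. The general case follows because $\nabla f$ is bounded.

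\subsection*{A.2. The equation of a ground state}
Let $u$ be a ground state for $W_0$. The minimum of the linear functional $F_\lambda'(u)$ over $\{|w|\le1,\ \av w=m'\}$ is attained at $u$ when $m'=m$. Its infimum is a convex function of $m'\in(-1,1)$, so it has a subgradient at $m$. Hence there is $\mu$ with
\[
\av{\nabla u\cdot\nabla(w-u)}\ge\lambda\av{(u-\mu)(w-u)}\qquad\text{for all }|w|\le1 .
\]
The usual penalization of the obstacle shows that $\Delta u\in L^\infty$; see \cite{BE}. By A.1, $u$ is continuous and belongs to $H^2$. So $\Delta u=0$ almost everywhere on $\{|u|=1\}$, and \eqref{EL} follows.

\subsection*{A.3. Recovery sequences}
Let $W=W_0$. For every set $A$ of finite perimeter there are functions $u_\lambda$ with $|u_\lambda|\le1$ such that, as $\lambda\to\infty$,
\[
u_\lambda\to2\one_A-1\ \text{ in }L^1,\qquad F_\lambda(u_\lambda)/\sqrt\lambda\to\pi P(A);
\]
see \cite{M2,BE}. For smooth $A$ one takes $u_\lambda=S(\sqrt\lambda\,d)$, where $d$ is the signed distance.

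\subsection*{A.4. Isoperimetric sets}
The boundary of an isoperimetric set in a flat torus is a smooth hypersurface of constant mean curvature, outside a closed set of dimension at most $n-8$. Every boundary point that is nearest to some point off the boundary is regular \cite{Gro}.

The same holds for the even reflection of an isoperimetric set in a box, because the reflected set is isoperimetric in the torus. Indeed, a competitor in the torus can be made even in each coordinate in turn: choose a half torus containing half of its volume, and reflect the half with smaller perimeter.

\subsection*{A.5. Modica's estimates}
Let $u$ be a bounded entire solution of $2\Delta u=\widetilde W'(u)$ in $\R^n$, where $\widetilde W$ is smooth and nonnegative on an open interval containing the closure of the range of $u$. Then $|\nabla u|^2\le\widetilde W(u)$, by \cite{M1}. Furthermore,
\[
r^{1-n}\int_{B_r(x)}\bigl(|\nabla u|^2+\widetilde W(u)\bigr)\,dx
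\]
is nondecreasing in $r$, by \cite{M3}.

\end{document}
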